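\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
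\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Feg}{Feg}
\DeclareMathOperator{\Deg}{Deg}

\title{Spetses for finite Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The non-crystallographic finite Coxeter groups possess unipotent degrees,
Fourier matrices and Green functions, although they are not Weyl groups.
These data have long been expected to come from the representation theory
of an unknown object, a \emph{spets}.

We construct this representation theory for every finite Coxeter group. A
twisted trace of the category of Soergel bimodules gives a category
depending on a parameter $q$. We classify its simple modules for every $q$,
and we prove that it is semisimple exactly when $q$ is not a root of the
order polynomial. It then has a Deligne--Lusztig theory which obeys
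Lusztig's multiplicity formula. At $q=1$ it contains a Springer sheaf, whose
constituents have the almost characters as their characteristic functions.
The proofs are uniform and use no algebraic group.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

The unipotent characters of a split reductive group $G(\Fq)$, with their
degrees, their Frobenius eigenvalues and their Fourier matrix, are governed
by the Weyl group~\cite{L84}. Lusztig and Malle found tables of the same
kind for the dihedral groups and for the types $H_3$ and $H_4$, where no
group $G$ exists~\cite{L93,L94}. Brou\'e, Malle and Michel~\cite{BMM} gave
the name \emph{spets} to the hypothetical object behind such tables. Achar
and Aubert~\cite{AA} supplied evidence from another side. They showed that
the Lusztig--Shoji algorithm for a dihedral group behaves as though it were
computing the stalks of a Springer sheaf. In all of this work the numbers
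are known, and the problem is to find the representations and the sheaves
which they describe.

Soergel bimodules exist for all Coxeter groups, so they are a natural place
to look. Lusztig attached to each two-sided cell a semisimple monoidal
subquotient $\cC$ of the category of Soergel bimodules~\cite{L14}. For Weyl
groups, the Drinfeld centres of these categories classify unipotent
character sheaves and unipotent representations~\cite{BFO2,L15}, and he
conjectured that they account for his tables in general. Elias and
Williamson~\cite{EW2} proved that $\cC$ is rigid. Rogel and Thiel~\cite{RT}
matched the $S$-matrix of its centre with the tabulated Fourier matrix for
the dihedral groups and for some cells in types $H_3$ and $H_4$. These
results treat one cell at a time and do not involve $q$. A single cell does
not contain the cohomology of Deligne--Lusztig varieties, the Hecke algebra
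or the Springer sheaf.

For a Weyl group, the whole category of unipotent representations is the
categorical trace of Frobenius on the Hecke category; see~\cite{E1,GRV}, and
\cite{E2} for a generic version. Reeves~\cite{Re} has recently studied
Lusztig's classification from this point of view. His argument takes
semisimplicity from the finite group $G(\Fq)$, and he raises the question of
proving it for an arbitrary finite Coxeter group.

In this paper we develop the theory for every finite Coxeter group $W$,
starting from Soergel bimodules alone. We study their twisted trace $\cT_v$,
where $v^2=q$. We show that for every $v$ the simple modules of $\cT_v$ are
classified by the Drinfeld centres above. We prove a Maschke theorem:
$\cT_v$ is semisimple if and only if $\prod(q^{d_i}-1)\ne0$, where the $d_i$
are the degrees of $W$. We then compare the characters of $\cT_u$ and
$\cT_v$ for two independent parameters, and find that the transition matrix
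is exactly the $S$-matrix. One special case of this identity is the analogue
of Lusztig's formula for the multiplicities in Deligne--Lusztig
characters~\cite[4.23]{L84}. At $v=1$ it says that the constituents of the
Springer sheaf give the almost characters, which for reductive groups is
part of a conjecture of Lusztig proved by Shoji~\cite{Sh}. Finally, the
resulting degrees agree with the generic degrees on the principal series.

The twisted trace is a construction of Beliakova, Putyra and
Wehrli~\cite{BPW}. The idea that a Fourier transform should come from
exchanging the two circles of a torus is familiar from topological field
theory; see~\cite{BN2}. What we add is a way of isolating $\cC$ inside
$\cT_v$ by means of the relative hard Lefschetz theorem of~\cite{EW2}, and a
way of separating the cells from one another by a vanishing theorem for
Hochschild homology. We do not treat non-real reflection groups or the
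cyclotomic Hecke algebras of~\cite{BMM}, and we do not carry the comparison
with the tables for $H_3$ and $H_4$ beyond~\cite{RT}.

Section~\ref{sect:trace} contains the definitions and the results that we
quote. In Section~\ref{sect:results} we state the main theorems and deduce
Deligne--Lusztig theory from them. Section~\ref{sect:compat} compares them
with the known cases. The proofs occupy Section~\ref{sect:proof}, except for
those concerning the Springer sheaf, which are in
Section~\ref{sect:springer}.

\section{The twisted trace}
\label{sect:trace}

Let $W$ be a finite Coxeter group with complexified reflection
representation $V$ and degrees $d_1,\dots,d_n$. Put
$P_W(q)=\prod_i (q^{d_i}-1)/(q-1)$, and let $\Feg_\chi(q)$ be the fake
degree of $\chi\in\Irr(W)$. Let $\cH$ be the Hecke algebra over
$\Z[u^{\pm1}]$, with standard basis $(H_w)$ and quadratic relations
$(H_s-u)(H_s+u^{-1})=0$. Its Kazhdan--Lusztig basis $(b_w)$ is normalized by
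$b_s=H_s+u^{-1}$. The structure constants in this basis are invariant under
$u\mapsto u^{-1}$. Let $\chi_u$ be the irreducible character of $\cH$ which
specializes to $\chi$ at $u=1$; its values lie in $\mathbb{R}[u^{\pm1}]$. If
$\tau$ is the trace with $\tau(H_w)=\delta_{w,1}$, the \emph{generic
degrees} $D_\chi$ are defined by
\begin{equation}\label{eqn:generic}
P_W(u^2)\,\tau=\sum_\chi D_\chi(u^2)\,\chi_u .
\end{equation}
For a graded vector space $N$, we write $u^{\deg}$ for the operator acting
by $u^k$ on $N^k$, and $\dim_uN$ for its trace.

\subsection{Soergel bimodules}
Let $R=\C[V]$, with linear forms in degree $2$. Let $\cB$ be the category of
Soergel bimodules, with morphisms of all degrees. We write $XY$ for
$X\otimes_RY$, and we also use juxtaposition for the tensor product of a
morphism with an object. The shift $\langle1\rangle$ raises degrees by one.
We use the following facts.
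\begin{itemize}
\item[(B1)] The split Grothendieck ring of $\cB$ is $\cH$, with
$[X\langle1\rangle]=u[X]$. Morphism spaces are free of finite rank over $R$
on either side, and the two actions of $R^W$ agree. Each $X$ has a two-sided
dual $X^\vee$, with evaluations and coevaluations of degree $0$. The
quotient of $X/[R,X]$ by its torsion is a free $R$-module of graded rank
$\tau([X])$. See~\cite{So}.
\item[(B2)] The indecomposable objects are the shifts of objects $B_w$ with
$[B_w]=b_w$, and $B_w^\vee\cong B_{w^{-1}}$. The algebra
$\sA=\End(\bigoplus_wB_w)$ is nonnegatively graded, and $\sA^0$ is spanned
by the identity maps of the $B_w$. See~\cite{So,EW1}.
\item[(B3)] The algebra $\sA/R^{>0}\sA$, whose modules form the category
$\mathcal O$ of $W$, is quasi-hereditary; see~\cite{Ab}. Hence it and $\sA$
have finite global dimension, and each has a finite resolution by finitely
generated projective bimodules over itself.
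\item[(B4)] Let $L$ denote right multiplication by a fixed strictly dominant
linear form. For $k\ge0$, the endomorphism $L^kB_y$ of $B_xB_y$ induces an
isomorphism from the perverse cohomology in degree $-k$ (the summands
$B_z\langle-k\rangle$) to that in degree $k$. This is the relative hard
Lefschetz theorem~\cite{EW2}.
\end{itemize}

We order the two-sided cells totally, beginning with $\{w_0\}$, in such a
way that the $b_w$ in any initial segment span a two-sided ideal of $\cH$.
For a cell $\bc$, let $\cJ$ consist of the sums of shifts of the $B_w$ with
$w$ in $\bc$ or in an earlier cell. Define $\cJ'$ in the same way using only
the earlier cells. Both are tensor ideals stable under duality. Let
$\bar\cB$ be the quotient of $\cB$ by the morphisms which factor through
$\cJ'$, and let $a$ be the value of Lusztig's $a$-function on $\bc$.

Let $\cC=\cC_\bc$ be the category of direct sums of the $B_x$ with
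$x\in\bc$, with morphisms of degree $0$. For $X,Y\in\cC$, the object $XY$ of
$\bar\cB$ is a sum of objects $B_z\langle k\rangle$ with $z\in\bc$ and
$|k|\le a$. The summands with $k=-a$ define an object $X*Y$ of $\cC$ and a
canonical morphism
\[
i\colon X*Y\longrightarrow XY\qquad\text{of degree $-a$.}
\]
In the same way, both $(X*Y)*Z$ and $X*(Y*Z)$ are identified with the part
of $XYZ$ of shift $-2a$. With this associator, $\cC$ is an indecomposable
pivotal multi-fusion category~\cite{L14,EW2}.

\subsection{Traces}
Let $K$ be a field containing $\C$, and let $v\in K^\times$. We extend
scalars to $K$ without comment.

\begin{defn}[\cite{BPW}]
Let $\cM$ be a rigid monoidal category with graded morphism spaces. The
category $\Tr_v(\cM)$ has the same objects as $\cM$. Its morphisms from $X$
to $Y$ are spanned by symbols $[Z,\varphi]$, linear in
$\varphi\colon XZ\to ZY$ and of the same degree as $\varphi$, subject to
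\begin{equation}\label{eqn:slide}
[Z',(hY)\circ\varphi]=v^{\deg h}\,[Z,\varphi\circ(Xh)]
\qquad(h\colon Z\to Z',\quad\varphi\colon XZ'\to ZY).
\end{equation}
Composition is $[Z',\psi]\circ[Z,\varphi]=[ZZ',(Z\psi)\circ(\varphi Z')]$. A
\emph{module} is a graded linear functor to graded vector spaces.
\end{defn}

One should picture $[Z,\varphi]$ on a cylinder, with $X$ at the bottom, $Y$
at the top, and $Z$ running around it. A morphism $f$ of $\cM$ gives a
morphism $[\one,f]$, again denoted by $f$. There are also \emph{rotations}
$r_{X,Y}=[X,1]\colon XY\to YX$. They are invertible and satisfy
\begin{equation}\label{eqn:rot}
r\circ(f\otimes g)=v^{\deg f}(g\otimes f)\circ r,
\qquad
r_{XY,Z}=r_{Y,ZX}\circ r_{X,YZ}.
\end{equation}
If $\varphi'\colon X\to ZYZ^\vee$ is the transpose of $\varphi$, then
\begin{equation}\label{eqn:gen}
[Z,\varphi]=(Y\,\ev)\circ r_{Z,YZ^\vee}\circ\varphi'.
\end{equation}
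Conversely, by the universal property of the trace~\cite{BPW}, a functor $N$
on $\cM$ with isomorphisms $N(XY)\to N(YX)$ satisfying \eqref{eqn:rot}
becomes a module through \eqref{eqn:gen}.

The \emph{Frobenius} of $X$ is $\theta_X=r_{X,\one}$. By \eqref{eqn:rot} and
\eqref{eqn:gen}, we have $\theta\circ f=v^{\deg f}f\circ\theta$ for every
homogeneous morphism $f$ of $\Tr_v(\cM)$.

A morphism $\varphi\colon XZ\to Z'X$ has a mate $ZX^\vee\to X^\vee Z'$. This
defines a morphism of the trace category
\[
\varphi^\sharp=[X^\vee,\text{mate of }\varphi]\colon Z\longrightarrow Z'.
\]
When $Z=Z'$, the endomorphisms $[Z,\varphi]$ of $X$ and $\varphi^\sharp$ of
$Z$ are obtained by cutting one diagram on a torus along two different
circles.

Our object of study is
\[
\cT_v=\Tr_v(\cB).
\]
Direct summands are taken in its graded idempotent completion. We call it
\emph{semisimple} if all its endomorphism algebras are finite-dimensional
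and semisimple. In that case, simple modules $\rho$ correspond to simple
objects, and $\rho(X)$ is the multiplicity space of that object in $X$.

\begin{rmk}
Suppose that $W$ is the Weyl group of $G$ and that $v^2=q$. The object $B_w$
of $\cT_v$ stands for the intersection cohomology of the closure of the
Deligne--Lusztig variety of $w$, with its Frobenius $\theta$. In particular,
$R$ stands for the permutation module on the rational Borel subgroups. For
$v=1$, the objects stand for sums of shifted unipotent character sheaves,
and $R$ stands for the Grothendieck--Springer sheaf~\cite{BN1}. This
dictionary explains our terminology. It is not used in any proof.
\end{rmk}

\subsection{The Fourier matrix}
The category $\Tr(\cC)=\Tr_1(\cC)$ is the tube category of $\cC$. It is
semisimple, and its modules form the Drinfeld centre of $\cC$, which is a
modular category; see~\cite{Mu,EGNO,RT}. Let $\cU(\bc)$ be the set of its
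simple modules, and put
\[
\cU(W)=\bigsqcup_\bc\cU(\bc).
\]
On $z\in\cU(\bc)$, the Frobenius acts by the twist $\omega_z$, a root of
unity. There is a unique matrix $(S_{z,z'})$ indexed by $\cU(\bc)$ such that
\begin{equation}\label{eqn:S}
\tr\bigl(\varphi^\sharp\mid z(Z)\bigr)
=\sum_{z'}S_{z,z'}\tr\bigl([Z,\varphi]\mid z'(X)\bigr)
\qquad\text{for all }\varphi\colon X*Z\to Z*X .
\end{equation}
It is the normalized $S$-matrix of the centre. (In a diagonal fusion block
$\cC_0$ of $\cC$, evaluate both sides on the primitive idempotent
$(\dim\cC_0)^{-1}\sum_Z\dim Z\,[Z,c_Z]$, where $c$ is the half-braiding of
$z'$.) In particular it is symmetric and unitary~\cite[Chapter~8]{EGNO}. We
put $S_{z,z'}=0$ when $z$ and $z'$ belong to different cells.

\section{Unipotent representations of a finite Coxeter group}
\label{sect:results}

\begin{thm}\label{thm:class}
Let $v\in K^\times$. For each cell $\bc$ and each $z\in\cU(\bc)$, there is a
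unique simple $\cT_v$-module $\rho^v_z$ which vanishes on $\cJ'$, and whose
restriction to $\cC$ lies in degrees $\ge-a$ and equals $z$ in degree $-a$.
Every simple $\cT_v$-module is a shift of exactly one $\rho_z^v$. The
Frobenius acts on $\rho_z^v(X)^k$ by $\omega_zv^k$.
\end{thm}

The action of $\Tr(\cC)$ on the lowest degree is defined in
Lemma~\ref{lem:lowest}.

\begin{thm}\label{thm:maschke}
The category $\cT_v$ is semisimple if and only if
\begin{equation}\label{eqn:order}
\prod_{i=1}^n(v^{2d_i}-1)\ne0 .
\end{equation}
In that case $[Z]\mapsto[Z,1]$ identifies $\End_{\cT_v}(R)^{\mathrm{op}}$
with the Hecke algebra over $K$ at $u=v$.
\end{thm}

We write $\rho_z=\rho_z^u$ when the parameter is an indeterminate $u$, and
we call these modules the \emph{unipotent representations} of $W$. By
Theorem~\ref{thm:maschke}, for each $\chi\in\Irr(W)$ there is a unique
$z_\chi\in\cU(W)$ such that $\rho_{z_\chi}(R)$ affords $\chi_u$, and
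$\rho_z(R)=0$ for all other $z$. Since $\theta_R=1$, the space
$\rho_{z_\chi}(R)$ lies in degree $0$, and $\omega_{z_\chi}=1$.

\begin{thm}\label{thm:fourier}
Suppose that $v$ satisfies \eqref{eqn:order}, and let $u$ be an
indeterminate over $K$. For every $z\in\cU(W)$ and every morphism
$\varphi\colon XZ\to ZX$ of degree $0$ in $\cB$,
\begin{equation}\label{eqn:fourier}
\tr\bigl(\varphi^\sharp u^{\deg}\mid\rho^v_z(Z)\bigr)
=\sum_{z'\in\cU(W)}S_{z,z'}
\tr\bigl([Z,\varphi]\,v^{-\deg}\mid\rho^u_{z'}(X)\bigr).
\end{equation}
\end{thm}

In the vector space with orthonormal basis $(\rho_z)$, define the
\emph{almost characters} and the \emph{Deligne--Lusztig characters} by
\[
\cR_\chi=\sum_zS_{z,z_\chi}\,\rho_z,
\qquad
\cR_w=\sum_\chi\chi(w)\,\cR_\chi .
\]

\begin{cor}\label{cor:DL}
Suppose that $v$ satisfies \eqref{eqn:order}.
\begin{enumerate}
\item For every $Z\in\cB$ we have
$\dim_u\rho^v_z(Z)=\sum_\chi S_{z,z_\chi}\,\chi_u([Z])$.
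\item The ungraded class of the object $B_w$ is $\sum_yP_{y,w}(1)\cR_y$,
where the $P_{y,w}$ are the Kazhdan--Lusztig polynomials. Hence each $\cR_w$
is an integral combination of unipotent representations.
\item The $\cR_\chi$ are orthonormal. Thus $\langle\cR_w,\cR_{w'}\rangle$
equals $|C_W(w)|$ if $w$ and $w'$ are conjugate, and $0$ otherwise.
\item The cell of $z_\chi$ is the first cell containing some $w$ with
$\chi_u(b_w)\ne0$. Thus almost characters from different families are
disjoint.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $X=R$ and $\varphi=1$ in \eqref{eqn:fourier}. Setting $u=1$ in
(1) gives the formula in (2), and integrality follows because
$(P_{y,w}(1))$ is unitriangular. Part (3) holds because $S$ is unitary. By
(1) and (3), $\chi_u$ is a combination of the functions $\dim_u\rho_z$ with
$z$ in the cell $\bc$ of $z_\chi$, so it vanishes on $\cJ'$. On the other
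hand, the central idempotent of $\chi_u$ in $\End(R)$ factors through an
object of $\cJ$. It is therefore a sum of morphisms $[Z,\varphi]$ in which
$\varphi\colon Z\to Z$ has degree $0$ and factors through $\cJ$. By
\eqref{eqn:slide} and (B2), these lie in the span of the $b_w$ with
$B_w\in\cJ$. So $\chi_u$ does not vanish on $\cJ$.
\end{proof}

Define the \emph{degree} of a unipotent representation by
\[
\Deg\rho_z=\sum_\chi S_{z,z_\chi}\Feg_\chi(q).
\]
The numbers $S_{z,z_\chi}$ are real by Corollary~\ref{cor:DL}(1). So part
(3) gives $\Deg\cR_\chi=\Feg_\chi$, and hence the familiar formula
$\Deg\cR_w=\prod_i(1-q^{d_i})/\det_V(1-qw)$.

Our last theorem concerns the value $v=1$, at which $\cT_v$ is not
semisimple. We regard the $\rho^1_z$ as the \emph{unipotent character
sheaves} of $W$, and the left side of \eqref{eqn:fourier} as the
characteristic function of $\rho_z^1$.

\begin{thm}\label{thm:springer}
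Let $K=\C$.
\begin{enumerate}
\item We have $\End_{\cT_1}(R)=R\rtimes W$, and the summands of sums of
shifts of $R$ form a direct factor of $\cT_1$. The simple modules of this
factor are the $\rho^1_{z_\chi}$, and $\rho^1_{z_\chi}(R)=\chi$.
\item Formula \eqref{eqn:fourier} holds for $v=1$ and $z=z_\chi$. That is,
the characteristic function of $\rho^1_{z_\chi}$ is the almost character
$\cR_\chi$.
\item For every $\chi\in\Irr(W)$, $\Deg\rho_{z_\chi}$ is the generic degree
$D_\chi$.
\end{enumerate}
\end{thm}

The algebra $\End_{\cT_1}(R)$ was computed by Elias and Lauda~\cite{EL},
and its derived version by Gorsky, Hogancamp and Wedrich~\cite{GHW}. We
recover the former computation in the course of the proof.

\section{Compatibility with known unipotent characters}
\label{sect:compat}

\subsection{Weyl groups}
For a Weyl group, the categories $\cC$ were determined in~\cite{BFO1,Os},
and $\cU(W)$ is Lusztig's parameter set for the unipotent characters.
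Corollary~\ref{cor:DL} then has the form of the main theorem of~\cite{L84}
for unipotent characters of split groups.

\subsection{Dihedral groups}
The group $I_2(m)$ has three cells. The outer two contribute the trivial and
the Steinberg representations. For the middle cell, $S$ is Lusztig's exotic
Fourier matrix~\cite{L94}, by~\cite{RT}. Thus the unipotent characters which
Lusztig attached to $I_2(m)$ are realized by the simple objects of $\cT_u$.

By Theorem~\ref{thm:springer}, the Springer sheaf decomposes in $\cT_1$ as
$R=\bigoplus_\chi\chi\otimes A_\chi$, and
\[
\dim_u\Hom(A_\chi,A_{\chi'})
=\frac{\Feg_{\chi\otimes\chi'}(q)}{\prod_i(1-q^{d_i})}\qquad(q=u^2).
\]
Up to a common factor and the substitution $q\mapsto q^{-1}$, this is the
matrix $\Omega$ to which the Lusztig--Shoji algorithm is applied
in~\cite{AA}.

\begin{example}
Let $m=5$ and $\gamma=(1+\sqrt5)/2$, and let $\chi_1$, $\chi_2$ be the
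two-dimensional characters, with fake degrees $q+q^4$ and $q^2+q^3$. The
middle cell gives the centre of the Fibonacci category. It has four simple
objects $z_{\chi_1},z_{\chi_2},z_+,z_-$, with twists $1,1,e^{\pm4\pi i/5}$,
and
\[
S=\frac1{\gamma\sqrt5}
\begin{pmatrix}
1&\gamma^2&\gamma&\gamma\\
\gamma^2&1&-\gamma&-\gamma\\
\gamma&-\gamma&-1&\gamma^2\\
\gamma&-\gamma&\gamma^2&-1
\end{pmatrix}.
\]
The representations $\rho_{z_\pm}$ have degree $q(q-1)^2(q+1)/\sqrt5$. They
do not occur in $R$ or in $B_s$, and each occurs once in $B_{st}$. For the
Coxeter element we find
\[
\cR_{st}=1+\mathrm{St}-\rho_{z_{\chi_1}}+\rho_{z_+}+\rho_{z_-}.
\]
\end{example}

\subsection{Types $H_3$ and $H_4$}
Our theorems apply to every cell in these types, including those for which
$\cC$ is not identified in~\cite{RT}. For the latter cells we do not claim
that $S$ agrees entry by entry with the tabulated matrix.

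\section{Proof of Theorems~\ref{thm:class}, \ref{thm:maschke}
and~\ref{thm:fourier}}
\label{sect:proof}

\subsection{Proof outline}
We treat the cells in increasing order. Modulo the earlier cells, the
operator $L^a$ produces a full idempotent. The algebra which it cuts out is
nonnegatively graded, and its degree zero part is the tube algebra of $\cC$.
This gives Theorem~\ref{thm:class}.

When \eqref{eqn:order} holds, the morphism spaces of $\cT_v$ have no higher
Hochschild homology. We may then resolve any object by objects of earlier
cells, and the resolution stays exact in $\cT_v$. This separates the cells
and gives Theorem~\ref{thm:maschke}. The same resolutions show that
\eqref{eqn:fourier} involves only one cell, and on that cell it reduces to
\eqref{eqn:S}.

\subsection{The lowest degree}
Fix a cell $\bc$, and put $\bar\cT_v=\Tr_v(\bar\cB)$. This is the quotient
of $\cT_v$ by the morphisms which factor through $\cJ'$. Indeed, if
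$\varphi$ factors through $\cJ'$, then so does $[Z,\varphi]$ by
\eqref{eqn:gen}, and the converse is clear from the formula for composition.
In this subsection and the next, $X$, $Y$, $Z$ are objects of $\cC$, and
bimodule maps are taken in $\bar\cB$.

A map $XZ\to Y$ of degree $-a$ is the same as a map out of the part of $XZ$
of shift $a$. So by (B4), the rule $\bar g=g\circ(L^aZ)\circ i$ gives
bijections
\begin{equation}\label{eqn:bar}
\begin{aligned}
\Hom^{-a}(XZ,Y)&\xrightarrow{\ \sim\ }\Hom_\cC(X*Z,Y),\\
\Hom^{-2a}(XZ,ZY)&\xrightarrow{\ \sim\ }\Hom_\cC(X*Z,Z*Y).
\end{aligned}
\end{equation}

We need an explicit form of the duality in $\cC$. The map
$\ev\circ(L^aZ)\colon Z^\vee Z\to R$ induces natural maps
$Y*(Z^\vee*Z)\to Y$ and $(Z^\vee*Z)*Y\to Y$. They commute with $*$ on the
free side, and they induce the same map on $Y*(Z^\vee*Z)*Y'$. They therefore
come from a single morphism $\overline\ev\colon Z^\vee*Z\to\one$ of $\cC$.
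Under the identifications
\[
\Hom^{-a}(XZ,Y)=\Hom^{-a}(X,YZ^\vee)=\Hom_\cC(X,Y*Z^\vee),
\]
the first bijection in \eqref{eqn:bar} is contraction with $\overline\ev$.
So $\overline\ev$ is the evaluation of a duality in $\cC$. Since bimodule
maps commute with $L$, we obtain the following.
\begin{itemize}
\item[$(*)$] For $\varphi\in\Hom^{-2a}(XZ,ZY)$, the transposes
$X\to ZYZ^\vee$ and $Z\to X^\vee ZY$ of $\varphi$, viewed as maps to
$Z*Y*Z^\vee$ and $X^\vee*Z*Y$, are the transposes of $\bar\varphi$ in $\cC$.
\end{itemize}

\begin{lem}\label{lem:lowest}
Let $N$ be a $\bar\cT_v$-module whose restriction to $\cC$ lies in degrees
$\ge m$. Then $\bar N(X)=N(X)^m$ is a $\Tr(\cC)$-module. For $\varphi$ of
degree $-2a$, the morphism $[Z,\bar\varphi]$ acts on it as
$v^a[Z,\varphi]\circ L^a$. The Frobenius of $\Tr(\cC)$ acts as $v^a\theta$.
\end{lem}

\begin{proof}
The maps $i$ identify $\bar N(X*Y)$ with $N(XY)^{m-a}$, and $\bar N(X*Y*Z)$
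with $N(XYZ)^{m-2a}$. So $r_{X,Y}$ gives a natural isomorphism
$\bar N(X*Y)\to\bar N(Y*X)$. As $i$ has degree $-a$, the relations
\eqref{eqn:rot} give
\[
v^{-a}\,r_{X*Y,Z}=r_{Y,Z*X}\circ r_{X,Y*Z}.
\]
Hence $\bar r=v^ar$ satisfies \eqref{eqn:rot} for $\cC$, and $\bar N$ is a
module.

Now compose \eqref{eqn:gen} with $L^a$. This operator passes through
$\varphi'$ and acts on the right of $Z^\vee$. It then passes through the
rotation, after which it stands between $Z^\vee$ and $Z$ and turns $\ev$
into $\overline\ev$. By $(*)$, the result is $v^{-a}$ times the expression
\eqref{eqn:gen} for $[Z,\bar\varphi]$.

Finally, $\theta_{XY}=r_{Y,X}\circ r_{X,Y}$ and
$\theta_{XY}\circ i=v^{-a}\,i\circ\theta_{X*Y}$. So $\bar r\circ\bar r$ acts
on $\bar N(X*Y)$ as $v^a\theta$. Take $Y$ to be the unit of $\cC$.
\end{proof}

\subsection{The simple modules}
Put $B=\bigoplus_{x\in\bc}B_x$, and let
\[
\sE=\End_{\bar\cT_v}(B),\qquad\sT=\End_{\Tr(\cC)}(B).
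\]

\begin{prop}\label{prop:layer}
The algebra $\sE$ lies in degrees $\ge-2a$. There is an element
$y\in\sE^{-2a}$ such that $e=yL^a$ is an idempotent with $\sE e\sE=\sE$. The
algebra $e\sE e$ is nonnegatively graded, and $e\sE^0e\cong\sT$. This
isomorphism gives the action of $\sT$ in Lemma~\ref{lem:lowest}.
\end{prop}

\begin{proof}
The space $\sE$ is the twisted coend over $Z$ of $\Hom(Z,B^\vee ZB)$, that
is, the trace of the functor $Z\mapsto B^\vee ZB$. This functor factors
through the inclusion of $\cJ$, and the trace of a composite of two functors
does not depend on their order. So we may restrict both the generators and
the relations \eqref{eqn:slide} to the objects $Z=B_z$ with $z\in\bc$.

The spaces $\Hom(BB_z,B_{z'}B)$ lie in degrees $\ge-2a$. By (B2), a relation
of degree $-2a$ involves only a scalar $h$. Thus
$\sE^{-2a}=\bigoplus_z\Hom^{-2a}(BB_z,B_zB)$, and \eqref{eqn:bar} gives a
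linear bijection
\[
\iota\colon\sT\to\sE^{-2a},\qquad[Z,\bar\varphi]\mapsto v^a[Z,\varphi].
\]

Give $\sE^{-2a}$ the associative product $f\bullet g=fL^ag$. Apply
Lemma~\ref{lem:lowest} to $N=\Hom(B,-)$ with $m=-2a$. It shows that
$t\cdot g=\iota(t)\bullet g$ is an action of $\sT$. In particular,
$y=\iota(1)$ is a left unit for $\bullet$.

The rule $[Z,\varphi]\mapsto[Z^\vee,\varphi^\vee]$ is a degree-preserving
anti-equivalence from $\bar\cT_{v^{-1}}$ to $\bar\cT_v$. It takes $B$ to
$B^\vee\cong B$. It takes $L$ to left multiplication by the same linear
form, which equals $v^2L$ by \eqref{eqn:rot}. So the existence of a left
unit for $v^{-1}$ gives a right unit for $v$, and $y$ is a two-sided unit.
Therefore
\[
\iota(tt')=tt'\cdot y=t\cdot\iota(t')=\iota(t)\bullet\iota(t').
\]

It follows that $e$ is idempotent and that $t\mapsto\iota(t)L^a$ is a
homomorphism $\sT\to e\sE^0e$. It is injective, since
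$\iota(t)L^ay=\iota(t)$. If $x\in e\sE^ke$, then $x=(xy)L^a$ with
$xy\in\sE^{k-2a}$. Hence the homomorphism is surjective, and $x=0$ if $k<0$.

Finally, let $N$ be the quotient of $\Hom(B,-)$ by the morphisms which
factor through $e$. If $N(B)=\sE/\sE e\sE$ were nonzero, then $e$ would act
as the identity on its lowest nonzero degree, by Lemma~\ref{lem:lowest}.
This is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Every simple module $N$ has a first cell $\bc$ on which it is nonzero. The
simple modules with a given first cell correspond, by $N\mapsto N(B)$, to
the simple graded $\sE$-modules. By Proposition~\ref{prop:layer}, these
correspond to the simple graded $e\sE e$-modules, which are the simple
$\sT$-modules placed in a single degree. The module $N(B)=\sE\cdot eN(B)$ is
bounded below. Its lowest degree is fixed by $e$, so it equals $eN(B)$. This
gives the classification. The operator $\theta v^{-\deg}$ is an endomorphism
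of $\rho_z^v$. By Lemma~\ref{lem:lowest} it acts by $\omega_z$ on $z$, and
hence on all of $\rho^v_z$.
\end{proof}

\subsection{Vanishing of Hochschild homology}
For $X,Y\in\cB$, let
\[
M(X,Y)=\bigoplus_{w,w'}\Hom(XB_w,B_{w'}Y)
=\bigoplus_{w,w'}\Hom(B_w,X^\vee B_{w'}Y).
\]
This is an $\sA$-bimodule, where we twist the right action by $v^{\deg}$. It
is finitely generated and projective as a right module. Write
$h(M)=\sA\otimes^{\mathbf L}_{\sA^e}M$ for the Hochschild complex of a
bimodule $M$. By definition, $\Hom_{\cT_v}(X,Y)=H_0\,h(M(X,Y))$.

\begin{lem}\label{lem:vanish}
Assume \eqref{eqn:order}. Then $h(M(X,Y))$ has homology only in degree $0$.
This homology is finite-dimensional, and $\dim_u\Hom_{\cT_v}(X,Y)$ is the
trace of the operator $b\mapsto[X^\vee]\,b\,[Y]$ on $\cH$.
\end{lem}

\begin{proof}
Put $M=M(X,Y)$, and let $M^\vee=\Hom_\sA(M,\sA)$ be its dual as a right
module. Let $f_1,\dots,f_n$ be fundamental invariants of $W$. They are
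central in $\sA$, so their left and right actions on Hochschild homology
agree. On $M$ and on $M^\vee$, the two actions of $f_j$ differ by the factor
$v^{\pm2d_j}\ne1$. Hence each $f_j$ kills the homology of $h(M)$. This
homology is finitely generated over $R^W$ by (B3), so it is
finite-dimensional. For the same reason, $h$ vanishes on any localization of
$M^\vee$ in which some $f_j$ is inverted.

Let $*$ denote the graded linear dual, and put
$\sA^!=\RHom_{\sA^e}(\sA,\sA^e)$. Since $\sA$ is a perfect bimodule and
$M^*=\sA^*\otimes_\sA M^\vee$, we have
\[
h(M)^*=\RHom_{\sA^e}(\sA,M^*)
=h(\sA^!\otimes^{\mathbf L}_\sA\sA^*\otimes_\sA M^\vee).
\]
Moreover,
\[
\sA^!\otimes^{\mathbf L}_\sA\sA^*=\RHom_{\sA^e}(\sA,\sA\otimes\sA^*)
=\varinjlim_k\RHom_\sA(\sA/\sA^{>k},\sA).
\]
As $\sA$ is finite and free over $R^W$, the last term is the extended
\v Cech complex of $\sA$ for $f_1,\dots,f_n$. By the previous paragraph only
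its first term contributes, and so $h(M)^*\cong h(M^\vee)$. The left side
lies in homological degrees $\le0$ and the right side in degrees $\ge0$.
This proves the vanishing.

In a projective bimodule resolution of $\sA$, the alternating sums of the
graded multiplicities form the inverse of the graded Cartan matrix. So the
graded Euler characteristic of $h(M)$ is the trace of the functor
$Z\mapsto X^\vee ZY$ on the split Grothendieck group.
\end{proof}

Let $\cJ$ be the ideal attached to some cell. Choose a minimal projective
resolution of the restriction of $\Hom_\cB(-,R)$ to $\cJ$. This is a complex
\[
\tilde E=(\cdots\to E_1\to E_0\to R),\qquad E_j\in\cJ,
\]
such that $\Hom_\cB(J,\tilde E)$ is exact for all $J\in\cJ$. By (B2), $E_j$
is a sum of objects $B_w\langle k\rangle$ with $k\ge j$. By adjunction,
$\Hom_\cB(J,X\tilde EY)$ is exact for all $X,Y\in\cB$. If $X$ or $Y$ lies in
$\cJ$, then all terms of $X\tilde EY$ lie in $\cJ$, so this complex is
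contractible.

\begin{lem}\label{lem:exact}
Assume \eqref{eqn:order}. For $J\in\cJ$ and $X\in\cB$, the functor
$\Hom_{\cT_v}(J,-)$ takes $X\tilde E$ and $X\tilde E^\vee$ to exact
complexes.
\end{lem}

\begin{proof}
Each $J^\vee B_{w'}X$ lies in $\cJ$. So $J^\vee B_{w'}X\tilde E$ is
contractible, and by duality so is $J^\vee B_{w'}X\tilde E^\vee$. Thus
$M(J,X\tilde E)$ and $M(J,X\tilde E^\vee)$ are exact complexes of bimodules.
Their terms are acyclic for $H_0\,h$ by Lemma~\ref{lem:vanish}, and this
functor has finite homological dimension by (B3).
\end{proof}

\subsection{Semisimplicity}
\begin{proof}[Proof of Theorem~\ref{thm:maschke}]
Assume \eqref{eqn:order}. Fix a cell $\bc$, and suppose by induction that
the full subcategory of $\cT_v$ on $\cJ'$ is semisimple. Morphism spaces are
finite-dimensional, so we can write $B=B'\oplus B''$ in $\cT_v$, where $B'$
is a summand of an object of $\cJ'$ and no nonzero summand of $B''$ has this
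property.

Every composite $J\to B''\to J_1$ with $J,J_1\in\cJ'$ is zero, since
otherwise a simple summand of $J$ would be a retract of $B''$. By
Lemma~\ref{lem:exact} for $\cJ'$, the map
\[
\Hom(J,B)\longrightarrow\Hom(J,BE_0^\vee)
\]
is injective, and $BE_0^\vee\in\cJ'$. Hence $\Hom(J,B'')=0$. The
anti-equivalence with $\cT_{v^{-1}}$ gives $\Hom(B'',J)=0$ in the same way.
Therefore
\[
\End_{\cT_v}(B)=\End(B')\times\sE .
\]

The graded dimension of the left side is invariant under $u\mapsto u^{-1}$,
by Lemma~\ref{lem:vanish}. So is that of the semisimple algebra $\End(B')$,
because its trace form is nondegenerate of degree $0$. The same then holds
for $\sE$, which must lie in degrees $\le2a$. If $x\in e\sE^ke$ with $k>0$,
then $x=y(L^ax)=0$. Thus $e\sE e=\sT$, and $\sE$ is semisimple. This
completes the induction.

By Lemma~\ref{lem:vanish}, $\End(R)$ has dimension $|W|$ and lies in degree
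$0$. By (B2) it is spanned by the $[B_w,1]$. Since $[Z]\mapsto[Z,1]$
reverses products and takes $u$ to $v$, we obtain the Hecke algebra.

Conversely, suppose that $v^{2d_j}=1$ for some $j$. Let $N(X)$ be the
quotient of $X$ by the elements $fx-v^{\deg f}xf$ with $f\in R$. The maps
$x\otimes x'\mapsto v^{\deg x}x'\otimes x$ make $N$ a $\cT_v$-module. Since
$B_{w_0}$ is a shift of $R\otimes_{R^W}R$, the space $N(B_{w_0})$ is a shift
of the quotient of $R$ by the elements $(1-v^{2d_i})f_i$. It is
infinite-dimensional, and it is cyclic over $R$. So $\End(B_{w_0})$ is
infinite-dimensional.
\end{proof}

\subsection{The Fourier transform}
\begin{proof}[Proof of Theorem~\ref{thm:fourier}]
Let $N=\rho_z^v$ with $z\in\cU(\bc)$. For $\varphi\colon XZ\to ZX$, put
\[
\lambda(\varphi)=\tr\bigl(\varphi^\sharp u^{\deg}\mid N(Z)\bigr).
\]
This vanishes on homogeneous $\varphi$ of nonzero degree. We take $\cT_u$
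over the field $K((u))$.

\emph{Step 1: $\lambda$ is a twisted trace on $\cT_u$.}
The following identities in $\cT_v$ come directly from the definitions, the
second by applying \eqref{eqn:slide} to $f^\vee$:
\begin{align}
\bigl((hX)\circ\varphi\circ(Xh')\bigr)^\sharp
  &=h\circ\varphi^\sharp\circ h',\label{eqn:s1}\\
\bigl(\varphi\circ(fZ)\bigr)^\sharp
  &=v^{\deg f}\bigl((Zf)\circ\varphi\bigr)^\sharp,\label{eqn:s2}\\
\bigl((\varphi_1X_2)\circ(X_1\varphi_2)\bigr)^\sharp
  &=\varphi_1^\sharp\circ\varphi_2^\sharp.\label{eqn:s3}
\end{align}
In \eqref{eqn:s2} we have $f\colon X\to Y$ and $\varphi\colon YZ\to ZX$. In
\eqref{eqn:s3} we have $\varphi_2\colon X_2Z\to Z'X_2$ and
$\varphi_1\colon X_1Z'\to Z''X_1$.

By \eqref{eqn:s1} and the identity $u^{\deg}h=u^{\deg h}hu^{\deg}$, the
function $\lambda$ respects the relations \eqref{eqn:slide} with parameter
$u$. So it defines a linear form on each $\End_{\cT_u}(X)$. We claim that
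\begin{equation}\label{eqn:twisted}
\lambda(g\circ f)=v^{\deg f}\lambda(f\circ g)
\end{equation}
for all homogeneous $f\colon X\to Y$ and $g\colon Y\to X$ in $\cT_u$. By
\eqref{eqn:gen} we may assume that $f$ is a bimodule map or a rotation. The
first case is \eqref{eqn:s2}. In the second case, let $f=r_{X_1,X_2}$ and
$g=[Z,\varphi]$. Then $f\circ g=[ZX_1,\varphi X_1]$ and
$g\circ f=[X_1Z,X_1\varphi]$. Regard $\varphi$ as a map
$X_2(X_1Z)\to(ZX_1)X_2$, and let $\psi\colon X_1(ZX_1)\to(X_1Z)X_1$ be the
identity. By \eqref{eqn:s3},
\[
(\varphi X_1)^\sharp=\varphi^\sharp\circ\psi^\sharp,
\qquad
(X_1\varphi)^\sharp=\psi^\sharp\circ\varphi^\sharp .
\]
As $\psi^\sharp$ has degree $0$, the two graded traces agree. This proves
\eqref{eqn:twisted}.

By Theorems~\ref{thm:class} and~\ref{thm:maschke}, $\cT_u$ is split
semisimple. So \eqref{eqn:twisted} implies that there are scalars
$c_{z'}\in K((u))$ with
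\[
\lambda(g)=\sum_{z'}c_{z'}\tr\bigl(g\,v^{-\deg}\mid\rho^u_{z'}(X)\bigr)
\qquad\text{for all $X$ and all }g\in\End_{\cT_u}(X).
\]
We must show that $c_{z'}=S_{z,z'}$.

\emph{Step 2: the earlier cells.}
If $X\in\cJ'$, then by \eqref{eqn:gen} the operator $\varphi^\sharp$ factors
through $N(X^\vee ZX)=0$. So $\lambda$ vanishes on $\End(X)$. Hence
$c_{z'}=0$ for $z'$ in a cell before $\bc$.

\emph{Step 3: the later cells.}
Let $\tilde E$ be the complex attached to $\cJ$, and let $X\in\cB$. The
objects $XE_j$ lie in $\cJ$, and $\Hom_\cB(J,\tilde EX)$ is exact for
$J\in\cJ$. So the identity of $X$ extends to a chain map
$\sigma\colon X\tilde E\to\tilde EX$ of degree $0$. Put
$p_j=[E_j,\sigma_j]\in\End_{\cT_u}(X)$. By \eqref{eqn:gen}, $p_j$ factors
through an object of $\cJ$.

Let $g=[Z,\varphi]$. The maps $(Z\sigma_j)\circ(\varphi E_j)$ representing
$p_j\circ g$ form, together with $\varphi$, a chain map
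$XZ\tilde E\to Z\tilde EX$. By \eqref{eqn:s1}, applying $\sharp$ to them
gives an endomorphism of the complex $N(Z\tilde E)$. This complex is exact
by Lemma~\ref{lem:exact}, since the semisimplicity of $\cT_v$ makes $N$ a
summand of $\Hom_{\cT_v}(J,-)$ for some $J\in\cJ$. It is finite-dimensional
in each degree, because the shifts in $E_j$ are at least $j$. Taking traces,
we find
\[
\lambda(g)=\sum_{j\ge0}(-1)^j\lambda(p_j\circ g)\qquad\text{in }K((u)).
\]
By linearity this holds for all $g\in\End_{\cT_u}(X)$.

Now let $z'$ lie in a cell after $\bc$. Take for $g$ a primitive idempotent
of degree $0$ belonging to $\rho^u_{z'}$. This module vanishes on $\cJ$, so
$p_j\circ g=0$ for all $j$. Hence $c_{z'}=0$.

\emph{Step 4: the cell $\bc$.}
Let $X,Z\in\cC$ and $\psi\in\Hom^{-2a}(XZ,ZX)$, and put
$\varphi=\psi\circ(L^aZ)$. In $\bar\cT_u$ we have
$[Z,\varphi]=[Z,\psi]\circ L^a$. By Proposition~\ref{prop:layer} and the
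proof of Theorem~\ref{thm:class}, this acts on $\rho^u_{z'}(X)$, for
$z'\in\cU(\bc)$, as $u^{-a}[Z,\bar\psi]$ in degree $-a$ and as zero in all
other degrees. By Steps 2 and 3,
\[
\lambda(\varphi)=u^{-a}v^{a}\sum_{z'\in\cU(\bc)}c_{z'}
\tr\bigl([Z,\bar\psi]\mid z'(X)\bigr).
\]
On the other hand, $L^aZ$ is also left multiplication on $Z$. So
\eqref{eqn:s1} and \eqref{eqn:rot} give
$\varphi^\sharp=v^{2a}\psi^\sharp\circ L^a$ in $\bar\cT_v$. By $(*)$, the
bijection \eqref{eqn:bar} takes the mate of $\psi$ to the mate of
$\bar\psi$. Thus $\varphi^\sharp$ acts on $N(Z)$ as $v^a\bar\psi^\sharp$ in
degree $-a$ and as zero elsewhere, and
\[
\lambda(\varphi)=u^{-a}v^{a}\tr\bigl(\bar\psi^\sharp\mid z(Z)\bigr).
\]
Every morphism $X*Z\to Z*X$ is of the form $\bar\psi$. Comparing with
\eqref{eqn:S}, we conclude that $c_{z'}=S_{z,z'}$.
\end{proof}

\section{The Springer sheaf and the unipotent degrees}
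\label{sect:springer}

In this section we prove Theorem~\ref{thm:springer}. Morphisms are taken in
$\cT_1$ unless we say otherwise. By \eqref{eqn:rot}, left and right
multiplication by $R$ agree in $\cT_1$, and $R^W$ acts centrally.

\begin{lem}\label{lem:free}
The $R$-modules $\Hom(R,B_w)$ and $\Hom(B_w,R)$ are free. Their graded ranks
are the traces on $\cH$ of right multiplication by $b_w$ and of left
multiplication by $b_{w^{-1}}$, respectively. In particular, these ranks are
invariant under $u\mapsto u^{-1}$.
\end{lem}

\begin{proof}
Make $\sA$ an $R$-algebra by left multiplication. Then $R$ acts centrally on
$M=M(R,B_w)$. By (B1), the bar complex of $M$ relative to $R$ consists of
free $R$-modules of finite rank, and its $H_0$ is $\Hom(R,B_w)$. Its
reduction modulo $R^{>0}$ computes the Hochschild homology of
$\sA/R^{>0}\sA$ with coefficients in $M/R^{>0}M$. The duality argument of
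Lemma~\ref{lem:vanish} applies to this algebra by (B3). The algebra is
finite-dimensional, so the direct limit in that argument is the algebra
itself, and \eqref{eqn:order} is not needed. Thus the reduced complex has
homology only in degree $0$. By Nakayama's lemma $H_0$ is free, and its rank
is the Euler characteristic computed in Lemma~\ref{lem:vanish}. For
$\Hom(B_w,R)$, use right multiplication instead.
\end{proof}

Let $\delta\in R^W$ be the discriminant, and put $Q=R[\delta^{-1}]$. After
inverting $\delta$, every Soergel bimodule is a summand of a sum of the
twisted bimodules $Q_w$ ($w\in W$), and $\Hom(Q_w,Q_{w'})=0$ for $w\ne w'$.
In the localized trace category, $Q_w$ is killed by all $f-w(f)$. These
elements generate the unit ideal of $Q$ if $w\ne1$. So every object of that
category is a summand of a sum of copies of $Q$, and $\End(Q)=Q\rtimes W$,
where $[B_s,1]=1+s$.

By Lemma~\ref{lem:free}, $\End(R)$ embeds in $Q\rtimes W$ and is free on
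$|W|$ generators of degree $0$. It contains $R$ and the elements $1+s$.
Hence it equals $\Lambda=R\rtimes W$.

Consider the $R$-bilinear pairing
\[
\Hom(B_w,R)\times\Hom(R,B_w)\longrightarrow\Lambda\longrightarrow R,
\]
where the last map takes the coefficient of $1\in W$. It is perfect after
inverting $\delta$. Its determinant in homogeneous bases is therefore
nonzero. By Lemma~\ref{lem:free} the determinant has degree $0$, so the
pairing is perfect. Equivalently, putting $P=\Hom(R,B_w)$, we have
$\Hom(B_w,R)=\Hom_\Lambda(P,\Lambda)$. The $\Lambda$-module $P$ is
projective, being free over $R$. So the evaluation map
$P\otimes_\Lambda R\to B_w$, in which $R$ denotes the object of $\cT_1$, is
split injective. Its complement has no morphisms to or from $R$. This proves
that $R$ generates a direct factor of $\cT_1$. The objects of the
complementary factor vanish when $\delta$ is inverted. The simple modules of
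the first factor are the shifts of the modules
\[
N_\chi(X)=\Hom(R,X)\otimes_\Lambda\chi\qquad(\chi\in\Irr(W)).
\]

To identify $N_\chi$, let $v$ be an indeterminate, and let $O$ be the
localization of $\C[v]$ at $v=1$. The category $\cT_v$ can be formed over
$O$, compatibly with base change, and its morphism spaces are finitely
generated over $O$ in each degree. Choose an $O$-lattice in
$\rho^v_{z_\chi}(R)$ which is stable under the Hecke algebra. It generates a
lattice in the whole module $\rho^v_{z_\chi}$. The reduction of this lattice
at $v=1$ is a $\cT_1$-module generated by its value $\chi$ at $R$. It
therefore vanishes on the complementary factor, and it equals $N_\chi$. It
also vanishes on the cells before that of $z_\chi$, and its lowest part on
that cell is $z_\chi$. Hence $N_\chi=\rho^1_{z_\chi}$, which proves (1).
Part (2) follows by setting $v=1$ in \eqref{eqn:fourier}. We also obtain
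\begin{equation}\label{eqn:dims}
\dim_uN_\chi(X)=\dim_u\rho^v_{z_\chi}(X)
=\sum_\psi S_{z_\chi,z_\psi}\,\psi_u([X]).
\end{equation}

For (3), let $N(X)$ be the quotient of $X/[R,X]$ by its torsion. This is a
$\cT_1$-module, the rotations being induced by
$x\otimes x'\mapsto x'\otimes x$. It is torsion-free, so it vanishes on the
complementary factor. Its value at $R$ is the natural $\Lambda$-module
$\C[V]$. Thus $N(X)=\Hom(R,X)\otimes_\Lambda\C[V]$. We filter $\C[V]$ by
degree and use (B1). With $q=u^2$, this gives
\[
\frac{\tau([X])}{(1-q)^n}=\dim_uN(X)
=\sum_\chi\frac{\Feg_\chi(q)}{\prod_i(1-q^{d_i})}\,\dim_uN_\chi(X).
\]
(This has the shape of Gomi's formula for the Markov trace~\cite{Go}, which
is stated in terms of the tabulated Fourier matrices.) Substituting
\eqref{eqn:dims} and using the symmetry of $S$, we find
\[
P_W(q)\,\tau=\sum_\psi\Bigl(\sum_\chi S_{z_\psi,z_\chi}\Feg_\chi(q)\Bigr)\psi_u
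=\sum_\psi(\Deg\rho_{z_\psi})\,\psi_u .
\]
Comparison with \eqref{eqn:generic} shows that $\Deg\rho_{z_\psi}=D_\psi$.
This completes the proof of Theorem~\ref{thm:springer}. \qed

\end{document}
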